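\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\begin{document}

\title{On the Number of Primitive Solutions of\\ Galois Thue Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F \in \Z[x,y]$ be an irreducible binary form of degree $d \geq 3$, a root of which generates a Galois extension of $\Q$. We prove that the inequality $0 < |F(x,y)| \leq m$ has at most
$$
C\, m^{3/d}\, d \exp\left(-\tfrac{1}{20}\sqrt{\log d}\right)
$$
primitive solutions, where $C$ is absolute. No condition is imposed on the heights of the solutions or on the discriminant of $F$. In particular, $|F(x,y)| = 1$ has $o(d)$ solutions, so the linear bound of Bombieri and Schmidt, which is sharp for general forms, is not sharp for Galois forms. The proof shows that few conjugates of a generator of a Galois field can be very close to rationals of comparable height. We also prove that an equation $F(x,y) = m$, with $F$ a Galois cubic form, can have arbitrarily many primitive solutions. This disproves, in degree three, a conjecture of Erd\H{o}s, Stewart and Tijdeman.
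\end{abstract}

\section{Introduction}

Let $F \in \Z[x,y]$ be an irreducible binary form of degree $d \geq 3$, let $m$ be a positive integer, and consider the \emph{Thue inequality}
\begin{equation} \label{eq:thue}
0 < |F(x,y)| \leq m.
\end{equation}
We are interested in its \emph{primitive} solutions, that is, in those with $\gcd(x,y)=1$. They are usually counted by attaching $x/y$ to a nearby root of $F(x,1)$, and then showing that one root cannot account for many solutions. Summation over the roots produces a factor $d$. In this way Bombieri and Schmidt \cite{bombieri-schmidt} proved that $|F(x,y)| = m$ has $O(d^{1+\omega(m)})$ primitive solutions, where $\omega(m)$ is the number of primes dividing $m$. Schmidt \cite[Chapter III]{schmidt} obtained the bound
\begin{equation} \label{eq:schmidt}
O\left(d\, m^{2/d}(1 + \log m^{1/d})\right)
\end{equation}
for (\ref{eq:thue}). The form $x^d + 2(x-y)(2x-y)\cdots(dx-y)$ shows that the factor $d$ is needed when $m=1$. Later work on general forms has therefore concentrated on the constant in front of it; see Akhtari \cite{akhtari} and, under the $abc$ inequality, Chudnovsky \cite{chudnovsky}. Smaller bounds are available for forms of a special shape, such as those with few nonzero coefficients \cite{mueller-schmidt}.

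Call $F$ a \emph{Galois form} if $\Q(\alpha)/\Q$ is Galois for a root $\alpha$ of $F(x,1)$. Mosunov \cite{mosunov1} compared approximations to two different numbers in the same field. He proved that, for exponents above $(d/2)+1$, two approximations of large height either have very different heights or are related by a linear fractional transformation. He deduced that, for a Galois form, (\ref{eq:thue}) has at most $1536$ primitive solutions $\pm(x,y)$ whose height exceeds a threshold depending on $F$ and $m$. This leaves open whether the Galois hypothesis has any effect on the \emph{total} number of solutions, since the factor $d$ in the example above comes from solutions of very small height.

We answer this question by comparing approximations to many conjugates at once. Below, $h$ is the absolute logarithmic Weil height, so that $h(x/y) = \log\max\{|x|,|y|\}$ for a fraction in lowest terms. The symbol $|\quad|_v$ stands for the usual absolute value or a $p$-adic one, extended to $\overline{\Q}$.

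\begin{thm} \label{thm:gap}
\emph{(A gap principle for many conjugates)} Let $\alpha$ generate a Galois extension of $\Q$ of degree $d$. Let $E$ and $B$ be real numbers such that
$$
E \geq 10^6, \qquad 300(\log E)^2 \leq \log d, \qquad B \geq \max\{1, h(\alpha)\}.
$$
Then there are fewer than $2d^{1 - 1/(10\log E)}$ conjugates $\alpha'$ of $\alpha$ for which some rational number $r$ satisfies
$$
h(r) \leq B \quad \text{and} \quad |\alpha' - r|_v \leq e^{-dB/E}.
$$
\end{thm}

Two features of Theorem \ref{thm:gap} matter for us. The exponent of approximation $d/E$ may be much smaller than $d$, and $B$ may be as small as the height of $\alpha$ itself. Together they allow us to reach all solutions of (\ref{eq:thue}), and we obtain our first main result.

\begin{thm} \label{thm:count}
There is an absolute constant $C_1$ such that, for every Galois form $F$ of degree $d \geq 3$ and every positive integer $m$, the inequality (\ref{eq:thue}) has at most
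$$
C_1\, m^{3/d}\, d\exp\left(-\tfrac{1}{20}\sqrt{\log d}\right)
$$
primitive solutions.
\end{thm}

Thus the number of primitive solutions is $o(d)$, uniformly for all Galois forms and all $m \leq 2^d$. To our knowledge no sublinear bound for this class was known, even for $m=1$. Our saving is smaller than any power of $d$, and the constant $C_1$ given by the proof is very large. We do not know whether the number of solutions of $|F(x,y)|=1$ is absolutely bounded for Galois forms.

Our second main result concerns the other factor, $d^{\omega(m)}$, in the bound of Bombieri and Schmidt. Chowla \cite{chowla}, Mahler \cite{mahler}, Silverman \cite{silverman} and Stewart \cite{stewart2} constructed cubic equations
\begin{equation} \label{eq:equation}
F(x,y) = m
\end{equation}
with many solutions, but the solutions they construct are not primitive. Erd\H{o}s, Stewart and Tijdeman \cite{est} conjectured that the number of primitive solutions of (\ref{eq:equation}) is bounded in terms of $d$ alone; we follow the formulation in \cite[Section 1]{mosunov2}. We show that this fails for $d=3$, and that it fails for every cubic field.

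\begin{thm} \label{thm:cubic}
Let $F_0 \in \Z[x,y]$ be a cubic form with nonzero discriminant. There is a number $C_2$, which depends only on $F_0$, with the following property. For every integer $n \geq 2$ there exist a form $F \in \Z[x,y]$ of content one and a positive integer
$$
m \leq \exp\left(C_2 n^3(\log n)^2\right)
$$
such that (\ref{eq:equation}) has at least $n$ primitive solutions. The form $F$ is obtained from $F_0$ by a substitution in $\operatorname{GL}_2(\Q)$ and multiplication by a rational number.
\end{thm}

If we take $F_0 = x^3 + x^2y - 2xy^2 - y^3$, then every $F$ in Theorem \ref{thm:cubic} is a Galois form. Degree three should be the only exception to the conjecture. Indeed, for $d \geq 4$ it follows from the Bombieri--Lang conjecture by the work of Caporaso, Harris and Mazur \cite{chm}, and a proof of the Bombieri--Lang conjecture was recently announced in \cite{openai}. That argument does not specify the dependence on $d$, and nothing in this article relies on it. Since $F$ varies with $n$, Theorem \ref{thm:cubic} is compatible with Stewart's conjecture \cite[Section 6]{stewart1}, in which $m$ is large in terms of $F$.

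Here is the plan of the article. Section \ref{sec:auxiliary} collects the standard tools. In Section \ref{sec:curves} we use Runge's method to show that two numbers which are close to rationals under many embeddings lie on a curve of small degree. These curves take the place of the linear fractional transformations in \cite{mosunov1}. In Section \ref{sec:field} we combine many of them into one function field of small genus. In Section \ref{sec:gap} we show that the Galois group induces more automorphisms on one of its subfields than the theorems of Hurwitz and Mazur permit, which proves Theorem \ref{thm:gap}. Theorem \ref{thm:count} is deduced in Section \ref{sec:count}. Section \ref{sec:cubic} contains the proof of Theorem \ref{thm:cubic} and can be read on its own.

\section{Auxiliary Results} \label{sec:auxiliary}

We first fix some notation. For every place $u$ of $\Q$ choose an extension of $|\quad|_u$ to $\overline\Q$. If $K/\Q$ is Galois with group $G$ of order $d$, then
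$$
h(\beta) = \frac1d\sum_u\sum_{w \in G}\log^+|w\beta|_u \qquad (\beta \in K),
$$
where $\log^+ t = \log\max\{1,t\}$. The \emph{length} $\mathcal L(P)$ of a polynomial $P$ is the sum of the absolute values of its coefficients. For nonzero $P \in \Z[X_1,\ldots,X_n]$ the triangle inequality gives
\begin{equation} \label{eq:height}
h(P(\beta_1,\ldots,\beta_n)) \leq \log\mathcal L(P) + \sum_{i=1}^n (\deg_{X_i}P)\,h(\beta_i).
\end{equation}
For a form $F = a\prod_{j=1}^d(x-\alpha_jy)$ we denote the discriminant by $D(F)$ and the Mahler measure by $M(F) = |a|\prod_j\max\{1,|\alpha_j|\}$. If $F \in \Z[x,y]$ is irreducible, then $dh(\alpha_j) \leq \log M(F)$.

\begin{lem} \label{lem:liouville}
\emph{(Liouville's inequality)} With $K$ and $G$ as above, let $\beta \in K$ be nonzero and let $W \subseteq G$. Then
$$
\sum_{w \in W}\log|w\beta|_v \geq -dh(\beta).
$$
In particular, $\log|\beta|_v \geq -h(\beta)$ when $\beta$ is rational.
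\end{lem}

\begin{proof}
The left-hand side is at least $-dh(1/\beta)$, and $h(1/\beta) = h(\beta)$.
\end{proof}

\begin{lem} \label{lem:siegel}
\emph{(Siegel's lemma)} A system of at most $N/2$ homogeneous linear equations in $N$ unknowns, with integer coefficients of absolute value at most $A \geq 1$, has a nonzero integer solution with entries of absolute value at most $NA$.
\end{lem}

\begin{proof}
See \cite[Section 2.9]{bombieri-gubler}.
\end{proof}

\begin{lem} \label{lem:factor}
Let $P \in \Z[X,Y]$ be nonzero with partial degrees at most $k$, and let $R$ divide $P$ in $\Z[X,Y]$. Then $\mathcal L(R) \leq 4^k\mathcal L(P)$.
\end{lem}

\begin{proof}
In terms of the Mahler measure in two variables, $\mathcal L(R) \leq 4^kM(R) \leq 4^kM(P) \leq 4^k\mathcal L(P)$; see \cite[Section 1.6]{bombieri-gubler}.
\end{proof}

\begin{lem} \label{lem:bezout}
Let $R \in \Q[X,Y]$ be irreducible with partial degrees at most $n$. If $R(\beta,\gamma) = 0$ and $\beta$ is algebraic of degree greater than $4n^2$, then the partial derivative $R_Y$ does not vanish at $(\beta,\gamma)$.
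\end{lem}

\begin{proof}
Since $\deg\beta > n$, the polynomial $R$ involves $Y$, so $R$ and $R_Y$ are coprime. By B\'ezout's theorem they have at most $4n^2$ common zeros. The point $(\beta,\gamma)$ has more than $4n^2$ conjugates.
\end{proof}

\begin{lem} \label{lem:subfields}
A separable field extension of degree $n$ has at most $n^{\log_2 n}$ intermediate fields.
\end{lem}

\begin{proof}
The intermediate fields correspond to the subgroups of a finite group which contain a given subgroup $H$ of index $n$. Adjoining a new coset of $H$ to such a subgroup at least doubles its order. Hence each of them is generated by $H$ and a list of $\lfloor\log_2 n\rfloor$ cosets, with repetitions allowed.
\end{proof}

We shall use Mazur's theorem \cite{mazur} in the following form: the torsion subgroup of the group of rational points of an elliptic curve over $\Q$ has order at most $16$.

\begin{lem} \label{lem:automorphisms}
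Let $\mathcal C$ be a smooth, projective, geometrically irreducible curve of genus $g$ over $\Q$. Let $\Gamma$ be a group of automorphisms of $\mathcal C$, defined over $\Q$, which preserves a finite set of at least three geometric points. Then $\#\Gamma \leq \max\{96, 84(g-1)\}$.
\end{lem}

\begin{proof}
For $g \geq 2$ this is Hurwitz's bound. For $g \leq 1$ only finitely many automorphisms fix three given points, so $\Gamma$ is finite. If $g=1$, the translations in $\Gamma$ form a subgroup of index at most $6$. They are rational torsion points of the Jacobian, so there are at most $16$ of them.

Suppose that $g=0$. An element of order $n$ acts on the three-dimensional $\Q$-space of vector fields with trace $1+\zeta+\zeta^{-1}$, where $\zeta$ is a primitive $n$-th root of unity. Hence $n \leq 6$. A finite subgroup of $\operatorname{PGL}_2(\CC)$ is cyclic, dihedral, or of order at most $60$, so $\#\Gamma \leq 60$.
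\end{proof}

\begin{lem} \label{lem:lewis-mahler}
\emph{(Lewis and Mahler \cite{lewis-mahler})} Let $F \in \Z[x,y]$ be irreducible of degree $d \geq 3$. For all integers $x$ and $y$ with $y \geq 1$ there is a root $\alpha$ of $F(x,1)$ such that
$$
\left|\alpha - \frac xy\right| \leq \frac{2^{d-1}d^{(d-1)/2}M(F)^{d-2}|F(x,y)|}{y^d}.
$$
\end{lem}

\begin{proof}
See \cite[Lemma 3]{stewart1}, and use $|D(F)| \geq 1$.
\end{proof}

\begin{lem} \label{lem:thue-siegel}
\emph{(The Thue--Siegel principle \cite{bombieri-mueller})} Let $\alpha_1$ and $\alpha_2$ be real conjugate algebraic numbers of degree $d \geq 3$, not necessarily distinct, which generate the same field. Put $b = \log 4 + 500^2d\,(h(\alpha_1) + 1/2)$. If rational numbers $r_1$ and $r_2$ satisfy
$$
\log|\alpha_i - r_i| < -1.42\sqrt d\,(b + h(r_i)) \qquad (i=1,2),
$$
then $b + h(r_2) \leq 41667d^2(b + h(r_1))$.
\end{lem}

\begin{proof}
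This is \cite[Lemma 2.9]{mosunov1} with $t = \sqrt{2/(d+500^{-2})}$ and $\tau = t/250$, as in \cite[Section 8]{mosunov1}.
\end{proof}

\section{Curves Through Well Approximated Points} \label{sec:curves}

From here to the end of Section \ref{sec:gap} we keep the hypotheses of Theorem \ref{thm:gap}. Put $K = \Q(\alpha)$, let $G$ be its Galois group, and set
$$
\mu = d/E, \qquad k = \lfloor E^3\rfloor, \qquad \ell = \lfloor\log_2k\rfloor + 2.
$$
Since $E \geq 10^6$ and $300(\log E)^2 \leq \log d$, we have
\begin{equation} \label{eq:parameters}
60 \leq \ell \leq 5\log E, \qquad k^{20\ell} \leq d, \qquad \ell + \log(\ell k^{2\ell}) \leq E.
\end{equation}

The next result is an instance of Runge's method; compare \cite[Section 9.6]{bombieri-gubler}. The auxiliary polynomial is made to vanish at the rational approximations rather than at the algebraic point. This keeps its degree independent of $d$.

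\begin{prop} \label{prop:runge}
Let $\gamma \in K$ satisfy $h(\gamma) \leq EB$, and let $W \subseteq G$ have at least $\sqrt d$ elements. Suppose that for each $w \in W$ there are rational numbers $r_w$ and $s_w$ of height at most $EB$ such that
$$
|w\alpha - r_w|_v \leq e^{-\mu B/2} \quad \text{and} \quad |w\gamma - s_w|_v \leq e^{-\mu B/2}.
$$
Then $R(\alpha,\gamma) = 0$ for some absolutely irreducible $R \in \Z[X,Y]$ with partial degrees at most $k$.
\end{prop}

\begin{proof}
Call $P \in \Z[X,Y]$ \emph{small} if its partial degrees are at most $k$ and $\mathcal L(P) \leq e^{10kEB}$. For such $P$, the numbers $P(\alpha,\gamma)$ and $P(r_w,s_w)$ have height at most $12kEB$ by (\ref{eq:height}). Each of $r_w$, $s_w$, $w\alpha$ and $w\gamma$ has absolute value at most $2e^{EB}$ at $v$. Since $\mu \geq 78kE$, it follows that
\begin{equation} \label{eq:transfer}
|wP(\alpha,\gamma) - P(r_w,s_w)|_v \leq \mathcal L(P)\cdot 2k(2e^{EB})^{2k}e^{-\mu B/2} \leq e^{-\mu B/3}.
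\end{equation}
Put $n = \lfloor (k+1)^2/2\rfloor$, so that $36kE^2 < n \leq \sqrt d$. We claim that every small $P$ has the following two properties.
\begin{enumerate}
\item If $P(\alpha,\gamma) = 0$, then $P(r_w,s_w) = 0$ for all $w \in W$.
\item If $P(r_w,s_w) = 0$ for $n$ elements $w \in W$, then $P(\alpha,\gamma) = 0$.
\end{enumerate}
By (\ref{eq:transfer}) and Lemma \ref{lem:liouville}, a failure of the first would give $\mu/3 \leq 12kE$. A failure of the second would give $n\mu/3 \leq 12dkE$, that is, $n \leq 36kE^2$. Both are false, which proves the claim.

Choose $n$ elements of $W$, and require a polynomial $P$ with partial degrees at most $k$ to vanish at the corresponding points $(r_w,s_w)$. After clearing denominators we get $n$ equations in $(k+1)^2$ unknowns, with integer coefficients of absolute value at most $e^{2kEB}$. Lemma \ref{lem:siegel} provides a nonzero solution with
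$$
\mathcal L(P) \leq (k+1)^4e^{2kEB} \leq e^{3kEB}.
$$
By the second property, $P(\alpha,\gamma) = 0$. Let $R \in \Z[X,Y]$ be a factor of $P$, irreducible over $\Q$, which vanishes at $(\alpha,\gamma)$. By Lemma \ref{lem:factor} both $R$ and $R_Y$ are small, and by Lemma \ref{lem:bezout} we have $R_Y(\alpha,\gamma) \neq 0$.

The two properties now show that $R$ vanishes at every $(r_w,s_w)$, while $R_Y$ fails to vanish at one of them. Thus the curve $R=0$ has a nonsingular rational point. Its geometric components are conjugate over $\Q$, so all of them pass through this point. Hence there is only one.
\end{proof}

\section{A Function Field of Small Genus} \label{sec:field}

Suppose that the conclusion of Theorem \ref{thm:gap} is false. Then there are a set $A \subseteq G$ and rational numbers $r_w$ such that
$$
h(r_w) \leq B \quad \text{and} \quad |w\alpha - r_w|_v \leq e^{-\mu B} \qquad (w \in A),
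$$
and the density $\theta = \#A/d$ is at least $2d^{-1/(10\log E)}$. By (\ref{eq:parameters}),
\begin{equation} \label{eq:density}
\theta/2 \geq d^{-1/100} \quad \text{and} \quad (\theta/2)^\ell \geq d^{-1/2}.
\end{equation}
Our aim is to express many conjugates of $\alpha$ as values of functions on one curve at one point.

\begin{defin}
For $T \subseteq G$ put $A_T = \{w \in G \colon wT \subseteq A\}$. The set $T$ is \emph{admissible} if $1 \in T$, $\#T \leq \ell$ and $\#A_T \geq \sqrt d$.
\end{defin}

\begin{lem} \label{lem:combination}
Let $T$ be admissible, and let $\gamma = \sum_{\sigma \in T}c_\sigma\sigma\alpha$ with integers $0 \leq c_\sigma \leq k^{2\ell}$. Then the conclusion of Proposition \ref{prop:runge} holds for $\gamma$.
\end{lem}

\begin{proof}
Take $W = A_T$ and $s_w = \sum_{\sigma \in T}c_\sigma r_{w\sigma}$. By (\ref{eq:height}) and (\ref{eq:parameters}), the heights of $\gamma$ and $s_w$ are at most $\ell B + \log(\ell k^{2\ell}) \leq EB$. Also $|w\gamma - s_w|_v \leq \ell k^{2\ell}e^{-\mu B} \leq e^{-\mu B/2}$.
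\end{proof}

We work inside the field of formal Laurent series $K((t))$, and put $x_1 = \alpha + t$. Suppose that $\sigma \neq 1$ and that $\{1,\sigma\}$ is admissible. Lemma \ref{lem:combination} gives an irreducible polynomial $R_\sigma$, with partial degrees at most $k$, which vanishes at $(\alpha,\sigma\alpha)$. By Lemma \ref{lem:bezout} neither of its partial derivatives vanishes there. So there is a unique series $x_\sigma \in K[[t]]$ with
$$
R_\sigma(x_1,x_\sigma) = 0, \qquad x_\sigma(0) = \sigma\alpha,
$$
and its coefficient of $t$ is nonzero.

Let $L \subseteq K((t))$ be a finite extension of $\Q(x_1)$. For $f \in L$, let $\deg_Lf$ be the degree over $\Q$ of the divisor of poles of $f$. It is subadditive for sums and products, and it equals $[L:\Q(f)]$ when $f$ is transcendental. In particular,
\begin{equation} \label{eq:degree}
\deg_Lx_\sigma \leq k\,[L:\Q(x_1)] \qquad \text{if } x_\sigma \in L.
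\end{equation}
The order of vanishing at $t=0$ defines a place of $L$. Its residue field is $K$, so it has degree $d$. Consequently, for $f \in L \cap K[[t]]$,
\begin{equation} \label{eq:vanishing}
f(0) = 0 \ \text{ and } \ \deg_Lf < d \quad \Longrightarrow \quad f = 0.
\end{equation}

\begin{lem} \label{lem:compositum}
Let $T$ be admissible and put $L_T = \Q(x_\sigma \colon \sigma \in T)$. Then $[L_T:\Q(x_1)] \leq k$, and $L_T$ is the function field of a geometrically irreducible curve over $\Q$ of genus at most $k^2$.
\end{lem}

\begin{proof}
Trivially $[L_T:\Q(x_1)] \leq k^\ell$. The element $z = \sum_{\sigma \in T}c_\sigma x_\sigma$ generates this extension as soon as its images under the different embeddings are distinct. This amounts to the nonvanishing of a nonzero polynomial of degree less than $k^{2\ell}$ in the $c_\sigma$. It can therefore be arranged with integers $1 \leq c_\sigma \leq k^{2\ell}$.

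Let $R$ be the polynomial given by Lemma \ref{lem:combination} for $\gamma = z(0)$. The series $R(x_1,z)$ vanishes at $t=0$. By (\ref{eq:degree}) its degree in $L_T$ is at most $k^{\ell+1}(1+\ell k) < d$. Hence $R(x_1,z) = 0$ by (\ref{eq:vanishing}). Thus $L_T$ is the function field of the curve $R=0$, which is geometrically irreducible and has partial degrees at most $k$.
\end{proof}

The selection argument in the next proof is of the kind known in combinatorics as dependent random choice \cite{fox-sudakov}.

\begin{prop} \label{prop:field}
There are an admissible set $T$ and a set $\Sigma \subseteq G$ with $\#\Sigma \geq d^{99/100}$ such that, for every $\sigma \in \Sigma$, the series $x_\sigma$ is defined and belongs to $L_T$.
\end{prop}

\begin{proof}
Choose an admissible set $T$ which is maximal subject to
$$
\#A_T \geq (\theta/2)^{\#T}d \quad \text{and} \quad [L_T:\Q(x_1)] \geq 2^{\#T-1}.
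$$
The set $\{1\}$ satisfies these conditions, so $T$ exists. Lemma \ref{lem:compositum} gives $2^{\#T-1} \leq k$, whence $\#T \leq \ell-1$. Define
$$
\Sigma = \left\{\sigma \in G \colon \#A_{T\cup\{\sigma\}} \geq (\theta/2)\#A_T\right\}.
$$
For $\sigma \in \Sigma$ the set $T \cup \{\sigma\}$ is admissible by (\ref{eq:density}). If $x_\sigma$ were not in $L_T$, then adjoining it would at least double the degree, contrary to the maximality of $T$. Finally,
$$
\sum_{\sigma \in G}\#A_{T\cup\{\sigma\}} = \sum_{w \in A_T}\#\{\sigma \colon w\sigma \in A\} = \theta d\,\#A_T.
$$
Each term on the left is at most $\#A_T$, and the terms with $\sigma \notin \Sigma$ contribute at most half of the total. Therefore $\#\Sigma \geq \theta d/2 \geq d^{99/100}$.
\end{proof}

\section{A Gap Principle for Many Conjugates} \label{sec:gap}

We now complete the proof of Theorem \ref{thm:gap}. Let $T$ and $\Sigma$ be as in Proposition \ref{prop:field}, and write $L = L_T$. By (\ref{eq:degree}) and Lemma \ref{lem:compositum},
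\begin{equation} \label{eq:k2}
[L:\Q(x_\sigma)] \leq k^2 \qquad (\sigma \in \Sigma).
\end{equation}
For $\tau \in G$ put $\Sigma_\tau = \Sigma \cap \tau^{-1}\Sigma$, and consider the subfields
$$
M_\tau = \Q(x_\sigma \colon \sigma \in \Sigma_\tau), \qquad M'_\tau = \Q(x_{\tau\sigma} \colon \sigma \in \Sigma_\tau)
$$
of $L$. We first lift the action of $\tau$ from numbers to functions.

\begin{lem} \label{lem:lift}
Suppose that $\Sigma_\tau$ is nonempty. There is an isomorphism $\varphi_\tau \colon M_\tau \to M'_\tau$ which preserves the order of vanishing at $t=0$ and maps $x_\sigma$ to $x_{\tau\sigma}$ for every $\sigma \in \Sigma_\tau$.
\end{lem}

\begin{proof}
Fix $\rho \in \Sigma_\tau$. Both $x_\rho - \rho\alpha$ and $x_{\tau\rho} - \tau\rho\alpha$ vanish to order exactly one at $t=0$. Hence
$$
\varphi\left(\sum_i a_i(x_\rho - \rho\alpha)^i\right) = \sum_i\tau(a_i)(x_{\tau\rho} - \tau\rho\alpha)^i
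$$
defines an automorphism of $K((t))$. It preserves orders, acts as $\tau$ on constant terms, and maps $x_\rho$ to $x_{\tau\rho}$.

Let $\sigma \in \Sigma_\tau$, and let $R \in \Q[X,Y]$ be irreducible with $R(x_\rho,x_\sigma) = 0$. By (\ref{eq:k2}) its partial degrees are at most $k^2$. Setting $t=0$ and applying $\tau$, we find that $R(\tau\rho\alpha,\tau\sigma\alpha) = 0$. So the element $R(x_{\tau\rho},x_{\tau\sigma})$ of $L$ vanishes at $t=0$. Its degree is at most $2k^4 < d$, and by (\ref{eq:vanishing}) it is zero.

Thus $x_{\tau\sigma}$ and $\varphi(x_\sigma)$ are roots of $R(x_{\tau\rho},Y)$ in $K[[t]]$ with the same constant term. Lemma \ref{lem:bezout} gives $R_Y(\tau\rho\alpha,\tau\sigma\alpha) \neq 0$, so the two roots are equal. We take for $\varphi_\tau$ the restriction of $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We have $\sum_\tau\#\Sigma_\tau = (\#\Sigma)^2$. By the Cauchy--Schwarz inequality, the number of triples $(\sigma,\rho,\tau)$ with $\sigma \in \Sigma_\tau$ and $\rho \in \tau\Sigma_\tau$ is at least $(\#\Sigma)^4/d$. So we can fix $\sigma,\rho \in \Sigma$ for which there are at least $(\#\Sigma)^2/d \geq d^{98/100}$ such elements $\tau$. For each of them,
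$$
\Q(x_\sigma) \subseteq M_\tau \subseteq L \quad \text{and} \quad \Q(x_\rho) \subseteq M'_\tau \subseteq L.
$$
By (\ref{eq:k2}) and Lemma \ref{lem:subfields}, the number of possibilities for the pair $(M_\tau,M'_\tau)$ is at most $k^{8\ell} \leq d^{2/5}$. Hence one pair $(M,M')$ occurs for more than $\sqrt d$ elements $\tau$.

Let $\tau_0$ be one of these elements. The maps $\varphi_{\tau_0}^{-1}\varphi_\tau$ are automorphisms of $M$. They are distinct, because $\varphi_\tau(x_\sigma)$ has constant term $\tau\sigma\alpha$ and $\sigma\alpha$ generates $K$. All of them preserve the place $t=0$ of $M$, which has degree $d \geq 3$ since $x_\sigma \in M$.

As a subfield of $L$, the field $M$ is the function field of a geometrically irreducible curve over $\Q$ of genus at most $k^2$. Lemma \ref{lem:automorphisms} yields $\sqrt d < 84k^2$, which contradicts (\ref{eq:parameters}).
\end{proof}

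\section{Counting Primitive Solutions of Galois Thue Inequalities} \label{sec:count}

This section is devoted to Theorem \ref{thm:count}. All implied constants are absolute. For bounded $d$ the theorem follows from (\ref{eq:schmidt}), so we may assume that
$$
E = \exp\sqrt{(\log d)/300}
$$
is at least $10^6$. Call a form \emph{reduced} if its Mahler measure is minimal in its $\operatorname{GL}_2(\Z)$-class. We shall prove the following.

\begin{prop} \label{prop:reduced}
Let $F$ be a reduced Galois form of degree $d$, put $U = M(F)^{1/d}$, and suppose that
\begin{equation} \label{eq:U}
U \geq 3^6m^{3/(2d)}.
\end{equation}
Then (\ref{eq:thue}) has $O(d\log d/E)$ primitive solutions with $|x| \leq y$.
\end{prop}

The passage from this statement to the general case is a device of Bombieri and Schmidt \cite{bombieri-schmidt}.

\begin{proof}[Proof of Theorem \ref{thm:count}]
Choose a prime $p$ with $2\cdot 3^{12}m^{3/d} \leq p \ll m^{3/d}$. The lattice $\Z^2$ is the union of its $p+1$ sublattices of index $p$, and a primitive vector stays primitive in any sublattice which contains it. The restriction of $F$ to one of these sublattices, in a suitable basis, is a reduced Galois form $F'$ with $|D(F')| \geq p^{d(d-1)}$.

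The inequality $|\alpha_i-\alpha_j| \leq 2\max\{1,|\alpha_i|\}\max\{1,|\alpha_j|\}$ gives
\begin{equation} \label{eq:discriminant}
|D(F')| \leq 2^{d(d-1)}M(F')^{2d-2}.
\end{equation}
So $M(F')^{1/d} \geq \sqrt{p/2}$, and (\ref{eq:U}) holds for $F'$. Apply Proposition \ref{prop:reduced} to $F'(x,y)$ and to $F'(y,x)$, and allow a simultaneous change of sign. Summing over the sublattices, we obtain
$$
O\left(m^{3/d}\,\frac{d\log d}{E}\right) = O\left(m^{3/d}\,d\exp\left(-\tfrac1{20}\sqrt{\log d}\right)\right)
$$
primitive solutions.
\end{proof}

For the rest of the section, $F$ is as in Proposition \ref{prop:reduced} and $\alpha_1,\ldots,\alpha_d$ are the roots of $F(x,1)$. Note that $h(\alpha_j) \leq \log U$ and $m \leq U^{2d/3}$. A \emph{solution} means a primitive solution of (\ref{eq:thue}) with $|x| \leq y$, so that $h(x/y) = \log y$. We measure its closeness to $\alpha_j$ by
$$
\lambda_j(x,y) = \log^+\frac{1}{2y^2|\alpha_j - x/y|}.
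$$
The first case of the next lemma, and the lemma after it, also go back to \cite{bombieri-schmidt}.

\begin{lem} \label{lem:lower}
Every solution satisfies $\sum_{j=1}^d\lambda_j(x,y) \geq 10^{-5}d\log(Uy)$.
\end{lem}

\begin{proof}
\textbf{Case 1.} Suppose that $\log y \leq 10^4\log U$. Choose integers $x'$ and $y'$ with $xy' - x'y = 1$ and $|y'| \leq y/2$. Then
$$
F(xX + x'Y,\ yX + y'Y) = F(x,y)\prod_{j=1}^d(X + \beta_jY),
$$
where
$$
\beta_j = \frac{x' - \alpha_jy'}{x - \alpha_jy} = \frac{y'}{y} - \frac{1}{y^2(x/y - \alpha_j)}.
$$
Hence $\max\{1,|\beta_j|\} \leq 3e^{\lambda_j(x,y)}$. Since $F$ is reduced, $U^d \leq m\prod_j\max\{1,|\beta_j|\}$. Using (\ref{eq:U}), we get
$$
\sum_j\lambda_j(x,y) \geq d\log U - \log m - d\log 3 \geq \frac d6\log U \geq 10^{-5}d\log(Uy).
$$

\textbf{Case 2.} Suppose that $\log y > 10^4\log U$. Let $s$ be the number of roots within distance $y^{-1/8}$ of $x/y$. Any two of them differ by at most $2y^{-1/8}$, so the argument for (\ref{eq:discriminant}) gives
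$$
1 \leq |D(F)| \leq (2U^2)^{d(d-1)}y^{-s(s-1)/8}.
$$
Thus $s(s-1) \leq 24d^2\log U/\log y \leq 0.0024d^2$, and so $s \leq d/10$. On the other hand, $\prod_j|\alpha_j - x/y| \leq my^{-d}$. Treating the $s$ nearby roots separately, we find that
$$
d\log y - \log m \leq \frac d8\log y + s\log(2y^2) + \sum_j\lambda_j(x,y).
$$
Since $\log m \leq 10^{-4}d\log y$ and $\log(2y^2) \leq 3\log y$, the last sum is at least $(d/2)\log y$. This is more than we need.
\end{proof}

\begin{lem} \label{lem:upper}
Let $\mathcal S$ be a nonempty set of solutions with $\log y \leq B$. Then, for each $j$,
$$
\sum_{(x,y)\in\mathcal S}\lambda_j(x,y) \leq B + \max_{(x,y)\in\mathcal S}\lambda_j(x,y).
$$
\end{lem}

\begin{proof}
Order the solutions with $\lambda_j > 0$ by the size of $y$. If $(x_1,y_1)$ and $(x_2,y_2)$ are consecutive, then
$$
\frac{1}{y_1y_2} \leq \left|\frac{x_1}{y_1} - \frac{x_2}{y_2}\right| \leq \frac{e^{-\lambda_j(x_1,y_1)}}{2y_1^2} + \frac{1}{2y_1y_2}.
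$$
So $\lambda_j(x_1,y_1) \leq \log(y_2/y_1)$. The sum of all terms except the last is therefore at most $B$.
\end{proof}

\begin{lem} \label{lem:ranges}
The values of $\log(Uy)$ at the solutions can be covered by $O(\log d)$ intervals of the form $[B/2,B]$.
\end{lem}

\begin{proof}
The solutions with $\log y < 10^6d\log U$ satisfy $\log U \leq \log(Uy) \leq (10^6d+1)\log U$, so they require $O(\log d)$ intervals.

For any other solution, Lemma \ref{lem:lewis-mahler} gives a root $\alpha_j$ with
$$
|\alpha_j - x/y| \leq M(F)^{2d}y^{-d} \leq y^{-d/2}.
$$
This root is real, for otherwise Lemma \ref{lem:liouville} would give $|\alpha_j - \overline{\alpha}_j| \geq (2U^2)^{-d} > 2y^{-d/2}$. The number $b$ in Lemma \ref{lem:thue-siegel} is at most $\log y$, and $2.84\sqrt d < d/2$. Since all roots generate the same field, that lemma applies to any two of these solutions. It gives $\log y_2 \leq 10^5d^2\log y_1$, so $O(\log d)$ further intervals suffice.
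\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduced}]
Let $\mathcal S$ be the set of solutions with $B/2 \leq \log(Uy) \leq B$. By Lemma \ref{lem:ranges} it is enough to show that $\#\mathcal S \leq 10^6d/E$. We may assume that $\mathcal S$ is nonempty, so that $B \geq \log U \geq \max\{1,h(\alpha_1)\}$.

Let $\Lambda_j$ be the maximum of $\lambda_j$ on $\mathcal S$. Since $h(\alpha_j - x/y) \leq 3B$, Lemma \ref{lem:liouville} gives $\Lambda_j \leq 3dB$ for every $j$. By Theorem \ref{thm:gap}, the number of indices $j$ with $\Lambda_j > dB/E$ is less than
$$
2d^{1-1/(10\log E)} = 2dE^{-30} \leq d/E.
$$
Summing $\lambda_j(x,y)$ over $j$ and over $\mathcal S$, and applying Lemmas \ref{lem:lower} and \ref{lem:upper}, we obtain
$$
\#\mathcal S\cdot 10^{-5}\,\frac{dB}{2} \leq dB + \sum_{j=1}^d\Lambda_j \leq dB + d\cdot\frac{dB}{E} + \frac dE\cdot 3dB \leq \frac{5d^2B}{E}.
$$
This is the required estimate.
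\end{proof}

\section{Cubic Thue Equations with Many Primitive Solutions} \label{sec:cubic}

It remains to prove Theorem \ref{thm:cubic}. As in \cite{chowla, mahler, silverman}, we start from many rational points on a cubic curve of positive rank. Those constructions multiply all the points by a common denominator, which destroys primitivity. We instead change the lattice, enlarging it at each prime in one direction only.

\begin{lem} \label{lem:points}
Let $F_0$ be as in Theorem \ref{thm:cubic}. There is a positive integer $m_0$ such that, for every $n \geq 2$, the equation $F_0(x,y) = m_0$ has $n$ distinct rational solutions $(x_i/z_i,\,y_i/z_i)$ with the following properties.
\begin{enumerate}
\item The integers $x_i$ and $y_i$ are coprime for each $i$.
\item The positive integers $m_0,z_1,\ldots,z_n$ are pairwise coprime.
\item $\log z_i \ll (n\log n)^2$, where the implied constant depends only on $F_0$.
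\end{enumerate}
\end{lem}

\begin{proof}
Take coprime integers $a$ and $b$ with $m_0 = F_0(a,b) > 0$. Let $\mathcal C$ be the smooth plane cubic $F_0(x,y) = m_0z^3$, let $J$ be its Jacobian, and put $P_0 = (a:b:1)$. Define $\pi\colon \mathcal C \to J$ by sending $P$ to the class of $3P - H$, where $H$ is a line section. The points with $z=0$ are flexes, so $\pi$ vanishes at them.

The map $\pi$ has finite fibres. Over $\CC$, rescaling $z$ identifies the curves belonging to different values of $m_0$, and this preserves both $\pi$ and the ratio $(x:y)$. So there are only finitely many ratios $(a:b)$ for which $\pi(P_0)$ has order at most $16$. We avoid them. By Mazur's theorem, $R = \pi(P_0)$ then has infinite order. For $j \geq 1$ put $P_j = P_0 + jR \in \mathcal C(\Q)$, so that
$$
\pi(P_j) = (3j+1)R.
$$
These points are distinct, and none of them lies on the line $z=0$. We regard them as points of $\Q^2$.

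Let $S$ be the finite set consisting of the primes which divide $3m_0D(F_0)$ and the other primes modulo which $R$ reduces to zero. Each group $J(\Q_p)$ is profinite. Hence there is a positive integer $q$ such that
\begin{equation} \label{eq:congruence}
P_j \in (a,b) + p\Z_p^2 \qquad \text{whenever } p \in S \text{ and } q \mid j.
\end{equation}
We use the first $n$ positive multiples $j$ of $q$ for which $3j+1$ is prime, and write the corresponding points as $(x_i/z_i,\,y_i/z_i)$ with $\gcd(x_i,y_i,z_i)=1$ and $z_i>0$. The prime number theorem for arithmetic progressions gives $j \ll n\log n$. The logarithmic height of $P_j$ is $O(j^2)$, which proves the third property.

By (\ref{eq:congruence}), no prime of $S$ divides any $z_i$. Suppose that $p \notin S$ divides the denominator of $P_j$. Then $P_j$ reduces to a flex of the smooth cubic $\mathcal C$ modulo $p$, so $(3j+1)R$ reduces to zero. Since $3j+1$ is prime and $R$ does not reduce to zero, $3j+1$ is the order of $R$ modulo $p$. Thus $p$ determines $j$, which proves the second property.

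Finally, a prime dividing $x_i$ and $y_i$ divides $m_0z_i^3$ but not $z_i$. It therefore belongs to $S$, which is impossible by (\ref{eq:congruence}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Let $Q_i = (x_i/z_i,\,y_i/z_i)$ be the points of Lemma \ref{lem:points}, and consider the lattice
$$
\Lambda = \Z^2 + \Z Q_1 + \cdots + \Z Q_n \subset \Q^2.
$$
We claim that every $Q_j$ is primitive in $\Lambda$. It suffices to check that $Q_j \notin p\Lambda_p$ for every prime $p$, where $\Lambda_p = \Lambda\otimes\Z_p$. If $p$ divides none of the $z_i$, then $\Lambda_p = \Z_p^2$ and this follows from $\gcd(x_j,y_j) = 1$.

Suppose that $p \mid z_i$. The index $i$ is unique, and $p \nmid m_0$. Complete $\mathbf u = (x_i,y_i)$ to a basis $\mathbf u,\mathbf e$ of $\Z^2$. Then
$$
\Lambda_p = \Z_pQ_i \oplus \Z_p\mathbf e,
$$
so $Q_i \notin p\Lambda_p$. For $j \neq i$ we have $Q_j \in \Z_p^2$, and
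$$
\Z_p^2 \cap p\Lambda_p = \Z_p\mathbf u \oplus p\Z_p\mathbf e.
$$
If $Q_j$ belonged to this module, then $Q_j \equiv c\mathbf u \pmod p$ for some $c \in \Z_p$, and
$$
m_0 = F_0(Q_j) \equiv c^3F_0(\mathbf u) = c^3m_0z_i^3 \equiv 0 \pmod p.
$$
This contradiction proves the claim.

Let $\mathbf e_1,\mathbf e_2$ be a basis of $\Lambda$, and put $F(x,y) = \kappa F_0(x\mathbf e_1 + y\mathbf e_2)$. Here $\kappa$ is the positive rational number for which $F$ has coprime integer coefficients. The coordinates of $Q_1,\ldots,Q_n$ in this basis are $n$ primitive solutions of $F(x,y) = m$ with $m = \kappa m_0$. In particular, $m$ is a positive integer.

Since $z_1\cdots z_n\Lambda \subseteq \Z^2$, we have $\kappa \leq (z_1\cdots z_n)^3$. The third property in Lemma \ref{lem:points} now gives $\log m \leq C_2n^3(\log n)^2$.
\end{proof}

\end{document}
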